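\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[letterpaper,margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rmk}[theorem]{Remark}

\def\T{\mathbb T}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\les{\lesssim}
\def\ges{\gtrsim}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Dimension of dispersive waves along lines]{The fractal dimension of dispersive waves along lines in space--time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of dispersive equations on the torus, with discontinuous data of bounded variation, along non--horizontal lines in space--time. When the dispersion relation is an integer polynomial of degree $d=2$ or $3$, we show that the graph has box dimension exactly $2-\frac1{2d}$ on almost every line of any given slope. This closes a gap left by Erdo\u{g}an and Shakan, and it carries over to the cubic NLS and KdV equations. For the Schr\"odinger equation with step data we find the dimension on every such line, confirming Berry's values $\frac74$ and $\frac54$. For $d\geq4$ we improve the saving in the upper bound from order $d^{-3}$ to order $d^{-2}$, and we obtain the exact dimension when some lower order coefficients are generic.
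\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\omega$ be a real polynomial of degree $d\geq 2$, and let $L_\omega$ be the Fourier multiplier with symbol $\omega$ on $\T=\R/(2\pi\Z)$. The initial value problem
$$
iu_t+L_\omega u=0,\qquad u(0,\cdot)=g,
$$
is solved by the series
\be\label{sol}
u(t,x)=\sum_{n\in\Z}\widehat g(n)e^{it\omega(n)+inx}.
\ee
The choices $\omega(n)=-n^2$ and $\omega(n)=n^3$ give the Schr\"odinger and Airy equations. Arkhipov and Oskolkov \cite{AO} proved that, for a real polynomial $P$, the sums $\sum_{1\leq|n|\leq N}e^{iP(n)}/n$ converge as $N\to\infty$ and are bounded in terms of $\deg P$ alone. Hence for $g\in BV(\T)$ the symmetric partial sums of \eqref{sol} are uniformly bounded and converge at every point. This paper is about the graph of the trace of $u$ on the line $x=c+vt$,
\be\label{trace}
F_{c,v}(t)=u(t,c+vt),\qquad c,v\in\R.
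\ee
The line is vertical if $v=0$ and oblique otherwise.

The question comes from the Talbot effect in optics, which Berry and Klein \cite{BK} modeled by the Schr\"odinger evolution of a step function. Berry \cite{Be} predicted that the graph of such a solution has dimension $\frac32$ at a typical time, $\frac74$ at a typical position, and $\frac54$ on certain diagonals. Rodnianski \cite{Ro} proved the first prediction; see \cite{At} for recent work on the density $|u|^2$. Oskolkov \cite{O1,O2} studied the continuity of traces and found sharp H\"older bounds on some special lines, and Oskolkov and Chakhkiev \cite{OC} obtained the H\"older exponent $\frac18-$ on almost every vertical line.

Erdo\u{g}an and Shakan \cite[Theorem 1.1]{ES} considered typical oblique lines. For $\omega$ with integer coefficients, a non--constant step function $g$, rational $v$ and a.e.~$c$, they proved that the trace is $C^\alpha$ for $\alpha<\frac1{d(2^d+1)}$, and that the larger of the upper box dimensions of its real and imaginary parts lies in
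$$
\Big[2-\frac1{2d},\ 2-\frac1{d(2^d+1)}\Big].
$$
Later work lowered the upper bound by improving the H\"older exponent. Brandes, Parsell, Poulias, Shakan and Vaughan \cite{BPPSV} reached $2-\frac1{4d}$ for $\omega(n)=n^d$, $d=2,3$. They also showed that their exponential sum estimate is optimal, so that this route cannot reach $2-\frac1{2d}$. For higher degrees see Chen and Shparlinski \cite{CS} and Baker, Chen and Shparlinski \cite{BCS}. The strongest estimate we know there is that of Chen, Miao, Yuan and Zhao \cite{CMYZ}. For $\omega(n)=n^d$ and vertical lines it leads to the bound $2-\frac1{dK_d}$, where $K_d=\min\{2^{d-1},\frac{d(d+1)}2\}$.

We estimate the dimension without passing through the H\"older exponent. Put
$$
p_d=2^{d-1}+2\quad(2\leq d\leq5),\qquad p_d=d(d-1)\quad(d\geq6).
$$
Let $\underline D(f;J)$ and $\overline D(f;J)$ be the lower and upper box dimensions of the union of the graphs of $\re f$ and $\im f$ over an interval $J$. Thus $\overline D$ is the quantity studied in \cite{ES}. Our main result is the following.

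\begin{theorem}\label{thm:main}
Let $\omega$ be a polynomial of degree $d\geq2$ with integer coefficients, let $g\in BV(\T)$ have at least one jump, and let $v\in\R$. For a.e.~$c$ the function $F=F_{c,v}$ is locally $C^\alpha$ for all $\alpha<\frac1{dp_{d+1}}$, and on every compact interval $J$
$$
2-\frac1{2d}\leq\underline D(F;J)\leq\overline D(F;J)\leq 2-\frac1{p_d}.
$$
In particular, for $d=2$ and $d=3$ the box dimension exists and equals $2-\frac1{2d}$. If $d$ is even, the bounds hold for $\re F$ and $\im F$ separately.
\end{theorem}

The table lists $\kappa$ when each bound is written as $2-1/\kappa$.
\begin{center}
\begin{tabular}{l|ccccc}
 & $d=2$ & $d=3$ & $d=4$ & $d=5$ & $d\geq6$\\ \hline
upper bound in \cite{ES} & 10 & 27 & 68 & 165 & $d(2^d+1)$\\
from \cite{BPPSV,CMYZ}, for $n^d$ & 8 & 12 & 32 & 75 & $d^2(d+1)/2$\\
Theorem \ref{thm:main} & 4 & 6 & 10 & 18 & $d(d-1)$\\
lower bound & 4 & 6 & 8 & 10 & $2d$
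\end{tabular}
\end{center}
The H\"older statement serves to give continuity for all real slopes and all data in $BV(\T)$. We do not improve the H\"older exponents known for rational slopes and step functions.

For the Schr\"odinger equation we can also remove the exceptional set of intercepts. Write $[g](x)=g(x+)-g(x-)$, and call the line $x=c+vt$ \emph{resonant} if
\be\label{res}
v\in\Z\quad\text{and}\quad [g](c+y)=e^{ivy}[g](c-y)\ \text{ for all } y.
\ee
If $g$ has a jump, then for each $v$ this allows only finitely many $c$ modulo $2\pi$, because the positions of the largest jumps must be symmetric about $c$.

\begin{theorem}\label{thm:every}
Let $\omega(n)=-n^2$, and let $g\in BV(\T)$ have at least one jump. Then $F=F_{c,v}$ is continuous for all $c,v\in\R$, and the following hold on every compact interval.

i) If the line is not resonant, the graphs of $\re F$, $\im F$ and $|F|^2$ have box dimension $\frac74$.

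ii) If $g$ is a step function and the line is resonant, these graphs have box dimension $\frac54$ when $v\neq0$, and $F$ is constant when $v=0$.
\end{theorem}

For example, Berry's particle in a box corresponds to $g(x)=\operatorname{sgn}\sin x$, and the lines $x=vt$ with $v$ even are resonant.

We expect the dimension in Theorem \ref{thm:main} to be $2-\frac1{2d}$ in every degree, but we have not proved this for any fixed integer polynomial with $d\geq4$. It would follow from a conjectural mean value estimate, see Remark \ref{rmk:conj}. It does hold in every degree once a few lower order coefficients are generic.

\begin{theorem}\label{thm:generic}
Let $\omega_0$ be a polynomial of degree $d$ with integer coefficients. Fix integers $2\leq k_1<\dots<k_m<d$ with $(m+2)(m+3)>2d$, and let
$$
\omega(n)=\omega_0(n)+\mu_1n^{k_1}+\dots+\mu_mn^{k_m}.
$$
Let $g\in BV(\T)$ have at least one jump, and let $v\in\R$. For a.e.~$(\mu,c)\in\R^m\times\R$ the function $F=F_{c,v}$ is continuous on $\R\setminus\{0\}$, and $\underline D(F;J)=\overline D(F;J)=2-\frac1{2d}$ for every compact interval $J\subset\R\setminus\{0\}$.
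\end{theorem}

One may always take $m=d-2$, and $m=1$ is enough for $d=4,5$. So for a.e.~$\mu$ the dimension is $\frac{15}8$ for the fourth order Schr\"odinger relation $n^4+\mu n^2$, and $\frac{19}{10}$ for the Kawahara relation $n^5+\mu n^3$.

Finally, the sharp values survive in the two nonlinear equations considered in \cite[Theorems 1.2 and 1.3]{ES}. The ranges previously known were $[\frac74,\frac{15}8]$ and $[\frac{11}6,\frac{23}{12}]$, for step data and a.e.~line of rational slope \cite{BPPSV}.

\begin{theorem}\label{thm:nonlin}
Let $g\in BV(\T)$ have at least one jump.

i) Let $u$ solve the Wick ordered cubic NLS equation
$$
iu_t+u_{xx}\pm\big(|u|^2-\tfrac1\pi\textstyle\int_0^{2\pi}|g|^2dx\big)u=0,\qquad u(0,\cdot)=g.
$$
On every non--resonant line, the graphs of the real and imaginary parts of $u(t,c+vt)$ over any compact interval have box dimension $\frac74$.

ii) Let $g$ be real valued, and let $u$ solve the KdV equation $u_t+u_{xxx}+uu_x=0$ with data $g$. For each $v\in\R$ and a.e.~$c$, the graph of $u(t,c+vt)$ over any compact interval has box dimension $\frac{11}6$.
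\end{theorem}

Section \ref{sec:red} reduces the problem to $L^p$ estimates. Theorems \ref{thm:main} and \ref{thm:generic} are proved in Section \ref{sec:poly}, and Theorems \ref{thm:every} and \ref{thm:nonlin} in Section \ref{sec:sch}.

\subsection{Notation}
\begin{itemize}
\item $\mathcal N(E,\delta)$ is the least number of $\delta$--balls covering $E$. The lower and upper box dimensions of $E$ are the lower and upper limits of $\log\mathcal N(E,\delta)/\log(1/\delta)$ as $\delta\to0$. It is enough to let $\delta$ run through small dyadic numbers, and we always do so.
\item Intervals $J,J',J^*$ are compact and have positive length. $J'\Subset J$ means that $J'$ lies in the interior of $J$.
\item $A\les B$ means $A=O(B)$, and $A\sim B$ means $A\les B\les A$. A sign after an exponent, as in $A\les N^{a+}$ or $A\ges\delta^{a+}$, means that the bound holds with $a+\epsilon$ for every $\epsilon>0$; similarly for $a-$. Constants may depend on $\epsilon$, $\omega$, $g$, $v$ and the intervals, and in statements about a single line also on $c$.
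\item Integrals over $\T$ use the normalized measure unless limits are shown. On $\R$ we put $\widehat\phi(\xi)=\int\phi(y)e^{-i\xi y}dy$.
\item $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from $\theta$ to $\Z$.
\end{itemize}

\section{Outline and reduction to mean value estimates}\label{sec:red}

With $h(n)=\omega(n)+vn$, the trace \eqref{trace} is
$$
F(t)=\sum_n\widehat g(n)e^{inc}e^{ith(n)}=\sum_{N\text{ dyadic}}F_N(t),
$$
where $F_N$ collects the terms with $N\leq|n|<2N$, and $n=0$ is put in $F_1$. A H\"older estimate is governed by the largest value of $F_N$, which by \cite{BPPSV} is much bigger than its typical value $N^{-1/2}$. The box dimension, however, depends only on the average oscillation of $F$ over short intervals. We bound this average by a moment of $F_N$. Integration in $c$ turns that moment into one over the whole torus $\T^2$. This removes the slope and adds a linear equation to the underlying counting problem.

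The use of a large sieve inequality for the upper bound, and of $L^4$--$L^1$ interpolation for the lower bound, goes back to Chamizo and C\'ordoba \cite{CC}. They treated smoother series of the type $\sum n^{-a}e^{itn^k}$; see also Chamizo and Ubis \cite{CU}. Interpolation also gives the lower bound in \cite{ES}.

For $f:\R\to\C$ define
$$
V_\delta(f;J)=\int_J\sup_{|s|\leq\delta}|f(t+s)-f(t)|\,dt.
$$
This is subadditive in $f$. The first lemma is standard, compare \cite[Chapter 11]{Fa}.

\begin{lemma}\label{lem:box}
Let $f$ be continuous near $J$, and let $0<\gamma\leq1$.

i) If $V_\delta(f;J)\les\delta^{\gamma-}$, then $\overline D(f;J)\leq2-\gamma$.

ii) If $V_\delta(f;J')\ges\delta^{\gamma+}$ for some $J'\Subset J$, then $\underline D(f;J)\geq2-\gamma$.
\end{lemma}
\begin{proof}
Divide $J$ into equal intervals $I$ of length between $\delta/2$ and $\delta$. By continuity, the covering number $\mathcal N$ of the union of the two graphs is $\sim\sum_I(1+\delta^{-1}\osc_If)$. For $t\in I$ the integrand in $V_\delta$ is at least $\frac12\osc_If$. For $t\in I\cap J'$ it is at most the sum of the oscillations over $I$ and its two neighbors on each side. Hence
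$\delta^{-2}V_\delta(f;J')\les\mathcal N\les\delta^{-1}+\delta^{-2}V_\delta(f;J)$.
\end{proof}

Below, functions depend measurably on a point of a probability space $\Omega$, and $\E$ is the average over $\Omega$. We use repeatedly that if $X_N\geq0$ and $\E X_N\les N^{a+}$ along a geometric progression, then almost surely $X_N\les N^{a+}$. Indeed, $\sum_NN^{-a-\epsilon}X_N$ has finite mean. The next lemma is Gallagher's form of the large sieve \cite{Ga}, applied to $|f|^p$.

\begin{lemma}\label{lem:sieve}
Let $J\Subset J^*$, $p\geq2$ and $\Lambda\geq1$. Suppose that $f$ is $C^1$ in $t$, with $\|f\|_{L^p(\Omega\times J^*)}\leq A$ and $\|f'\|_{L^p(\Omega\times J^*)}\leq\Lambda A$. Then for $\delta<\dist(J,\partial J^*)$
$$
\E V_\delta(f;J)\les A\min\{\delta\Lambda,(\delta\Lambda)^{1/p}\},\qquad \E\sup_J|f|\les A\Lambda^{1/p}.
$$
\end{lemma}
\begin{proof}
We have $V_\delta(f;J)\leq2\delta\int_{J^*}|f'|$, which settles the case $\delta\Lambda\leq1$. Otherwise use
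$$
\sup_{|s|\leq\delta}|f(t+s)|^p\leq|f(t)|^p+p\int_{t-\delta}^{t+\delta}|f|^{p-1}|f'|.
$$
By H\"older's inequality, the integral of the right side over $\Omega\times J$ is $\les A^p(1+\delta\Lambda)$. This gives the first claim. The second follows in the same way from $\sup_J|f|^p\leq|J|^{-1}\int_J|f|^p+p\int_J|f|^{p-1}|f'|$.
\end{proof}

\begin{prop}\label{prop:upper}
Let $U\subset\R$ be open, $p,q\geq2$ and $0<\sigma<1$. Suppose that for every $J\subset U$
\begin{align}
\|F_N\|_{L^p(\Omega\times J)}+N^{-d}\|F_N'\|_{L^p(\Omega\times J)}&\les N^{-\frac dp+},\label{hp}\\
\|F_N\|_{L^q(\Omega\times J)}+N^{-d}\|F_N'\|_{L^q(\Omega\times J)}&\les N^{-\frac dq-\sigma+}.\label{hq}
\end{align}
Then almost surely $F$ is locally $C^\alpha$ on $U$ for all $\alpha<\sigma/d$, and $V_\delta(F;J)\les\delta^{\frac1p-}$ for every $J\subset U$.
\end{prop}
\begin{proof}
It suffices to consider the countably many $J$ with rational endpoints. We apply Lemma \ref{lem:sieve} with $\Lambda=N^d$. By \eqref{hq},
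\be\label{supN}
\E\sup_J|F_N|\les N^{-\sigma+}.
\ee
So almost surely $\sup_J|F_N|\les N^{-\sigma+}$ and $\|F_N'\|_{L^q(J)}\les N^{d-\frac dq-\sigma+}$. For $t,t'\in J$ this gives
$$
|F_N(t)-F_N(t')|\les N^{-\sigma+}\min\big\{1,(N^d|t-t'|)^{1-\frac1q}\big\}.
$$
Summing in $N$ proves the H\"older bound, since $d(1-\frac1q)>\sigma$.

By \eqref{hp} we have $\E V_\delta(F_N;J)\les\delta^{1/p}N^{0+}$ for all $N$. We use this for $N\leq\delta^{-1/\sigma}$. For larger $N$ we use \eqref{supN} on a slightly larger interval. The total is $\E V_\delta(F;J)\les\delta^{\frac1p-}$, and the almost sure bound follows.
\end{proof}

For lower bounds, fix a Schwartz function $\psi$ such that $\widehat\psi$ is supported in $(\frac12,4)$ and equals $1$ on $[1,2]$. Put $\psi_\delta=\delta^{-1}\psi(\cdot/\delta)$. Note that $\int\psi=0$.

\begin{lemma}\label{lem:lower}
Let $f$ be bounded and measurable on $\R$, and let $J'\Subset J$. Then
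\be\label{L1V}
\|f*\psi_\delta\|_{L^1(J')}\les V_\delta(f;J)+\delta.
\ee
If $0<\gamma<1$, $\|f*\psi_\delta\|_{L^2(J')}\ges\delta^\gamma$ and $\|f*\psi_\delta\|_{L^4(J')}\les\delta^{\gamma-}$, then both $\|f*\psi_\delta\|_{L^1(J')}$ and $V_\delta(f;J)$ are $\ges\delta^{\gamma+}$.
\end{lemma}
\begin{proof}
Write $f*\psi_\delta(t)=\int\psi(y)\big(f(t-\delta y)-f(t)\big)dy$. If $\delta|y|\leq\dist(J',\partial J)$, we break the increment into at most $1+|y|$ steps of length at most $\delta$. Its $L^1(J')$ norm is then at most $(1+|y|)V_\delta(f;J)$. The other $y$ contribute $O(\delta)$, which proves \eqref{L1V}. The second claim follows from this and the inequality $\|G\|_2^3\leq\|G\|_1\|G\|_4^2$.
\end{proof}

We will also use Wiener's theorem, see \cite{Ka}. If a finite measure $\nu$ on $\T$ has an atom, then
\be\label{wiener}
\sum_{n\in I}|\widehat\nu(n)|^2\ges|I|
\ee
for all sufficiently long intervals $I$ of integers. The position of $I$ does not matter, since $|I|^{-1}|\sum_{n\in I}e^{iny}|$ depends only on $|I|$ and $y$.

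\section{Polynomial dispersion relations}\label{sec:poly}

\subsection{The lower bound}
The next proposition extends the lower bound of \cite{ES} to real slopes, real coefficients and all small scales.

\begin{prop}\label{prop:lower}
Let $\omega$ be a real polynomial of degree $d\geq2$, let $g\in BV(\T)$ have a jump, and let $v\in\R$. For a.e.~$c$ and every $J$ we have $V_\delta(F;J)\ges\delta^{\frac1{2d}+}$. If $d$ is even, the same is true of $\re F$ and $\im F$.
\end{prop}
\begin{proof}
Reversing time if necessary, assume that $h$ has positive leading coefficient. Fix $J'\Subset J$ with rational endpoints, and put $N=\delta^{-1/d}$. By bounded convergence,
$$
G:=F*\psi_\delta=\sum_nb_ne^{inc}e^{ith(n)},\qquad b_n=\widehat g(n)\widehat\psi(\delta h(n)).
$$
Here $b_n=O(1/N)$, and $b_n=0$ unless $|n|\sim N$. Write $G=G^++G^-$ according to the sign of $n$. If $d$ is odd, then $G^-=0$. The set of $n>0$ with $\delta h(n)\in[1,2]$ is an interval of length $\sim N$, so \eqref{wiener} applied to $dg$ gives $\sum|b_n|^2\ges1/N$.

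We first bound the $L^4$ norm. Let $\phi_1\in C_c^\infty(\R)$ satisfy $\phi_1\geq1_{J'}$. When we expand $\int_\T\int_\R\phi_1|G^\pm|^4dt\,dc$, the integral in $c$ leaves only quadruples $(n,n+a,n+a+b,n+b)$. These four integers have the same sign and size $\sim N$, so
$$
|h(n)-h(n+a)+h(n+a+b)-h(n+b)|=\Big|\int_0^a\!\!\int_0^bh''(n+s+s')\,ds'ds\Big|\ges|ab|.
$$
The decay of $\widehat{\phi_1}$ now gives
$$
\int_\T\int_{J'}|G^\pm|^4dt\,dc\les N^{-3}\sum_{|a|,|b|\les N}(1+|ab|)^{-2}\les N^{-2}.
$$
Thus $\|G\|_{L^4(J')}\les N^{-\frac12+}$ for a.e.~$c$.

Next let $\phi\geq0$ be smooth and supported in $J'$, with $\int\phi=1$. Then
\be\label{L2}
\int\phi|G|^2dt=\sum_{n,m}b_n\overline{b_m}\,e^{i(n-m)c}\,\widehat\phi\big(h(m)-h(n)\big).
\ee
The diagonal contributes $\sum|b_n|^2\ges1/N$. If $n\neq m$ have the same sign, then $|h(n)-h(m)|\ges N$, and these terms add up to $O(N^{-10})$. Terms with opposite signs occur only for even $d$. They give $2\re X(c)$, where $X$ is the sum over $n>0>m$. For fixed $k=n-m$, the function $h(n)-h(n-k)$ has derivative $\ges N^{d-1}$ in the relevant range of $n$. Hence the coefficient of $e^{ikc}$ in $X$ is $O(N^{-2})$. There are $O(N)$ values of $k$, so $\|X\|_{L^2(\T)}\les N^{-3/2}$, and $|X(c)|\les N^{-\frac32+}$ for a.e.~$c$. Therefore $\|G\|_{L^2(J')}\ges N^{-1/2}$ for a.e.~$c$. Lemma \ref{lem:lower} with $\gamma=\frac1{2d}$ proves the first claim.

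If $d$ is even, then $h$ is bounded below, so $\overline F*\psi_\delta=0$ for small $\delta$. Thus $(\re F)*\psi_\delta=G/2$ and $(\im F)*\psi_\delta=G/(2i)$, and the same lemma applies.
\end{proof}

\subsection{The upper bound}
We use the following case of Wooley's extension of the Vinogradov mean value theorem; see also Bourgain, Demeter and Guth \cite{BDG}.

\begin{theorem}[{\cite[Theorem 1.1]{Wo}}]\label{thm:wooley}
Let $\varphi_1,\dots,\varphi_k$ be integer polynomials of distinct positive degrees. For $p=k(k+1)$ and any complex numbers $b_n$,
$$
\Big\|\sum_{|n|\leq N}b_ne^{i(\alpha_1\varphi_1(n)+\dots+\alpha_k\varphi_k(n))}\Big\|_{L^p(\T^k)}\les N^{0+}\Big(\sum_{|n|\leq N}|b_n|^2\Big)^{1/2}.
$$
\end{theorem}

The hypothesis in \cite{Wo} is that the Wronskian of $\varphi_1',\dots,\varphi_k'$ is not identically zero, which holds when the degrees are distinct and positive. For the small degrees we combine this with Hua's differencing argument, which Br\"udern and Robert \cite{BR} used for the pair $(n,n^d)$.

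\begin{prop}\label{prop:mean}
Let $\omega$ be an integer polynomial of degree $d\geq2$, and let $|b_n|\leq1$. For $2\leq j\leq d+1$,
$$
\int_{\T^2}\Big|\sum_{|n|\leq N}b_ne^{it\omega(n)+inx}\Big|^{p_j}dt\,dx\les N^{p_j-j+}.
$$
\end{prop}
\begin{proof}
All the $p_j$ are even, so by orthogonality we may assume $b_n=1$. Call the resulting sum $f$, and let $I_p=\int_{\T^2}|f|^p$. For even $p$ this counts the solutions, with $|n_l|\leq N$, of
$$
\sum_{l=1}^p(-1)^ln_l=\sum_{l=1}^p(-1)^l\omega(n_l)=0.
$$

Let $2\leq k\leq d$ and $p=k(k+1)$. Sort the solutions by the values of $\sum_l(-1)^ln_l^i$ for $2\leq i\leq k-1$. There are $O(N^{k(k-1)/2-1})$ possibilities. The number of solutions for each is a Fourier coefficient of the $p$th power of the modulus of the sum in Theorem \ref{thm:wooley}, for the system $(n,\dots,n^{k-1},\omega)$. It is therefore $\les N^{p/2+}$, and
$$
I_{k(k+1)}\les N^{k^2-1+}=N^{k(k+1)-(k+1)+}.
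$$
Taking $k=j-1$ proves the cases $j=3$ and $j\geq6$. The case $j=2$ follows from $\|f\|_4\leq\|f\|_6$.

It remains to pass from $j$ to $j+1$ when $j\in\{3,4\}$ and $j\leq d$. Put $i=j-1$, so that $p_{j+1}=p_j+2^i$. We apply Weyl differencing $i$ times \cite[Lemma 2.3]{Va}. Since $i\geq2$, the linear term disappears:
$$
|f(t,x)|^{2^i}\les N^{2^i-i-1}\sum_m r(m)e^{itm}.
$$
Here $r(m)$ counts certain tuples $(y_1,\dots,y_i,n)$ of integers of size $O(N)$ with $y_1\cdots y_iR(n;y)=m$. The integer polynomial $R$ has degree $d-i\geq1$ in $n$, and its leading coefficient does not depend on $y$. Thus $r(0)\les N^i$, and $r(m)\les N^{0+}$ for $m\neq0$ by the divisor bound. Multiply by $|f|^{p_j}$ and integrate. The term $m=0$ produces $I_{p_j}$. The other terms count $p_j$--tuples that satisfy the linear equation, each with weight $\les N^{0+}$. Hence
$$
I_{p_{j+1}}\les N^{2^i-i-1}\big(N^iI_{p_j}+N^{p_j-1+}\big)\les N^{p_{j+1}-(j+1)+}.\qedhere
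$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\Omega=\T$, the space of intercepts. For fixed $t$, the map $c\mapsto c+vt$ preserves measure on $\T$. Since $\omega$ has integer coefficients, it follows that
$$
\int_J\int_\T\Big|\sum_{|n|<2N}b_ne^{inc+ith(n)}\Big|^pdc\,dt\les\int_{\T^2}\Big|\sum_{|n|<2N}b_ne^{it\omega(n)+inx}\Big|^pdt\,dx.
$$
The coefficients of $F_N$ and of $N^{-d}F_N'$ are $O(1/N)$. So Proposition \ref{prop:mean} gives
$$
\|F_N\|_{L^{p_j}(\T\times J)}+N^{-d}\|F_N'\|_{L^{p_j}(\T\times J)}\les N^{-j/p_j+},\qquad j=d,\ d+1.
$$
These are \eqref{hp} and \eqref{hq} with $p=p_d$, $q=p_{d+1}$ and $\sigma=1/p_{d+1}$. The theorem follows from Propositions \ref{prop:upper} and \ref{prop:lower} and Lemma \ref{lem:box}. Note that $p_2=4$ and $p_3=6$.
\end{proof}

\begin{rmk}\label{rmk:conj}
Suppose that $I_{2d}\les N^{d+}$ for a given $\omega$. Then \eqref{hp} holds with $p=2d$, and the same proof shows that the dimension is exactly $2-\frac1{2d}$. This estimate is an analog of Hardy and Littlewood's Hypothesis $K^*$ with an additional linear equation. We can prove it only for $d\leq3$.
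\end{rmk}

\subsection{Generic lower order terms}
\begin{proof}[Proof of Theorem \ref{thm:generic}]
Fix $B\geq1$. Let $\Omega=[-B,B]^m\times\T$ with normalized measure, and let $q=(m+2)(m+3)>2d$. Suppose $0\notin J$. For $t\in J$, the map
$$
(\mu,c)\mapsto(t\mu_1,\dots,t\mu_m,c+vt)\in\T^{m+1}
$$
sends the measure on $\Omega$ to one whose density is bounded uniformly in $t$. We integrate in $t$ as well, and apply Theorem \ref{thm:wooley} to $(n,n^{k_1},\dots,n^{k_m},\omega_0)$. This gives $\|F_N\|_{L^q(\Omega\times J)}\les N^{-\frac12+}$. The same bound holds for $N^{-d}F_N'$, which is a combination, with bounded factors $1,\mu_1,\dots,\mu_m$, of sums whose coefficients are $O(1/N)$ and independent of $\mu$.

Thus \eqref{hq} holds with $\sigma=\frac12-\frac dq>0$, and \eqref{hp} holds with $p=2d$ by H\"older's inequality. Proposition \ref{prop:upper} with $U=\R\setminus\{0\}$ gives continuity and the upper bound. Proposition \ref{prop:lower} applies for each $\mu$ and gives the lower bound.
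\end{proof}

\section{The Schr\"odinger equation on every line}\label{sec:sch}

\subsection{Quadratic sums}
In place of the average over $c$ we now use bounds that are uniform in $x$. Define
$$
M_N(t)=\sup_x\max_{N'\leq N}\Big|\sum_{n=1}^{N'}e(tn^2+xn)\Big|,\qquad T_N(t,x)=\sum_{|n|>N}\frac{e(tn^2+xn)}n.
$$
We recall the classical estimate of Hardy and Littlewood \cite{HL}, see also \cite{FJK}: if $(a,q)=1$ and $|t-\frac aq|\leq q^{-2}$, then
\be\label{HL}
M_N(t)\les Nq^{-1/2}+q^{1/2}.
\ee
For $N\geq1$, let $q(t,N)$ be the largest denominator not exceeding $N$ of a continued fraction convergent $a/q$ of $t$. Then $|t-\frac aq|\leq\frac1{qN}$. Results like the following lemma appear in \cite{O1,O2,BCS}; we prove the form that we need.

\begin{lemma}\label{lem:gauss}
i) $\int_0^1M_N(t)^4dt\les N^{2+}$.

ii) $|T_N(t,x)|\les q(t,N)^{-\frac12+}$, uniformly in $t$, $x$ and $N\geq1$.

iii) For all $x_0,v\in\R$, the function $t\mapsto T_0(t,x_0+vt)$ is continuous.
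\end{lemma}
\begin{proof}
Let $a/q$ be a convergent of $t$, let $q'$ be the next denominator, and put $\beta=t-\frac aq$. Then $\frac1{2qq'}\leq|\beta|\leq\frac1{qq'}$. If $t=a/q$ we set $q'=\infty$.

If $q\leq N<q'$, then \eqref{HL} for both convergents gives $M_N(t)\les q^{-1/2}\min\{N,|\beta|^{-1/2}\}$. The fourth power of this has integral $O(N^2q^{-2})$ in $\beta$. Summing over $a/q$ with $q\leq N$ proves i).

Write $\Sigma(N_1,N_2)=\sum_{N_1<|n|\leq N_2}e(tn^2+xn)/n$. Partial summation and \eqref{HL} with $q'$ give
\be\label{A}
|\Sigma(N_1,N_2)|\les\sqrt{q'}/N_1\qquad(1\leq N_1\leq N_2\leq q'<\infty).
\ee
For a second estimate, expand $e(an^2/q)=\sum_{b\bmod q}\gamma_be(-bn/q)$. The $\gamma_b$ are normalized Gauss sums, so $|\gamma_b|\leq\sqrt{2/q}$. Put $\theta_b=x-b/q$. We pair $n$ with $-n$ and remove $e(\beta n^2)$ by partial summation. For $N_1\leq N'\leq N_2$, the sums $\sum_{N_1<n\leq N'}\sin(2\pi n\theta)/n$ are $\les\min\{1,(N_1\|\theta\|)^{-1},N_2\|\theta\|\}$. Therefore
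\be\label{B}
|\Sigma(N_1,N_2)|\les\frac{1+|\beta|N_2^2}{\sqrt q}\sum_{b\bmod q}\min\Big\{1,\frac1{N_1\|\theta_b\|},N_2\|\theta_b\|\Big\}.
\ee
Now let $q\leq N_1\leq N_2\leq q'$. Using \eqref{B} for $|n|\leq\sqrt{qq'}$ and \eqref{A} for larger $|n|$, we get $|\Sigma(N_1,N_2)|\les q^{-1/2}\log(2q)$. The denominators of the convergents grow at least geometrically, so summing over those from $q(t,N)$ onward proves ii).

For iii), partial sums are continuous and $T_N\to0$ pointwise. So it suffices to show that for each $t_0$
\be\label{cont}
\lim_{N\to\infty}\limsup_{t\to t_0}|T_N(t,x_0+vt)|=0.
\ee
Suppose $t_0$ is irrational. Given $Q$, we have $q(t,N)>Q$ for all large $N$ and all $t$ near $t_0$, and ii) applies.

Suppose $t_0=a/q$ in lowest terms, and let $t=t_0+\beta$ with $\beta\neq0$ small. By Legendre's theorem $a/q$ is a convergent of $t$, and $q'\sim(q|\beta|)^{-1}$. Fix $N$, and put $K=N^{1/3}$ and $L=K|\beta|^{-1/2}$. For small $\beta$ we have $N\leq L\leq q'$, and
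$$
T_N=\Sigma(N,L)+\Sigma(L,q')+T_{q'}.
$$
The last term tends to $0$ with $\beta$, by ii). The middle term is $O(1/K)$, by \eqref{A}. For the first term we use \eqref{B}, where $\theta_b=x_0+vt_0-b/q+v\beta$. If $x_0+vt_0-b/q\in\Z$, then $L\|\theta_b\|\leq K|v||\beta|^{1/2}\to0$. For every other $b$, $\|\theta_b\|$ stays bounded below. Hence the upper limit in \eqref{cont} is $O(K^2/N+1/K)=O(N^{-1/3})$, with a constant depending on $t_0$, $x_0$ and $v$.
\end{proof}

\subsection{The dimension on every line}
\begin{proof}[Proof of Theorem \ref{thm:every}]
We replace $t$ by $-t$, so that
$$
F(t)=\sum_n\widehat g(n)e^{inc}e^{ith(n)},\qquad h(n)=n^2-vn.
$$
Since $\widehat g(n)=\frac1{2\pi in}\int_{[0,2\pi)}e^{-iny}dg(y)$ for $n\neq0$, the part of $F$ with $|n|>N$ equals
\be\label{tail}
\frac1{2\pi i}\int_{[0,2\pi)} T_N\Big(\frac t{2\pi},\frac{c-vt-y}{2\pi}\Big)dg(y).
\ee
Taking $N=0$, we see that $F$ is continuous, by Lemma \ref{lem:gauss} iii) and bounded convergence.

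\emph{Reduction.} Suppose $v\in\Z$. Then $h(n)=h(v-n)$, so $F$ is unchanged if we replace $c$ by $0$ and $g$ by
$$
\widetilde g(x)=\tfrac12\big(g(c+x)+e^{ivx}g(c-x)\big).
$$
Indeed, the $n$th Fourier coefficient of $\widetilde g$ is the average of $\widehat g(m)e^{imc}$ over $m=n$ and $m=v-n$. The jump of $\widetilde g$ at $y$ is $\frac12([g](c+y)-e^{ivy}[g](c-y))$. So by \eqref{res}, $\widetilde g$ has a jump unless the line is resonant. If the line is resonant and $g$ is a step function, then $\widetilde g$ agrees a.e.\ with a Lipschitz function whose derivative is $\frac{iv}2e^{ivx}g(c-x)$. For $v=0$ this makes $\widetilde g$ and $F$ constant. For $v\neq0$ the derivative is a function of bounded variation with a jump.

We may therefore assume the following, with $k=1$ in part i) and $k=2$ in part ii). The $k$th derivative of $g$ is a measure $\nu$ with an atom, and either $v\notin\Z$, or $v\in\Z$, $c=0$ and $\widehat g(n)=\widehat g(v-n)$ for all $n$. Put $\gamma=\frac{2k-1}4$. By Lemma \ref{lem:box}, it suffices to prove for every $J$ that
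\be\label{two}
\delta^{\gamma+}\les V_\delta(f;J)\les\delta^{\gamma-},\qquad f=\re F,\ \im F,\ |F|^2.
\ee
Let $w$ be a sequence supported on $|n|\sim N$, with supremum and total variation $O(1)$. We write $\widehat g(n)=\widehat\nu(n)/(in)^k$, sum by parts under the integral against $\nu$, and apply Lemma \ref{lem:gauss} i). This gives
\be\label{L4}
\Big\|\sum_nw(n)\widehat g(n)e^{inc}e^{ith(n)}\Big\|_{L^4(J)}\les N^{-k}\big\|M_{CN}(\tfrac{t}{2\pi})\big\|_{L^4(J)}\les N^{\frac12-k+}.
\ee

\emph{Upper bound.} Since $F$ is bounded, it is enough to treat $f=F$. The estimate \eqref{L4} applies to $F_N$ and to $N^{-2}F_N'$. So Lemma \ref{lem:sieve}, with $\Omega$ a single point, gives
$$
V_\delta(F_N;J)\les N^{\frac12-k+}\min\{\delta N^2,(\delta N^2)^{1/4}\}.
$$
For $k=2$ the sum over all dyadic $N$ is $\les\delta^{\frac34-}$, as required.

For $k=1$ the sum over $N\leq\delta^{-1/2}$ is $\les\delta^{\frac14-}$. What remains is \eqref{tail} with some $N=N_0\sim\delta^{-1/2}$. For $t\in J$ let $Q(t)\leq N_0$ be the least value of $q(\frac{t+s}{2\pi},N_0)$ for $|s|\leq\delta$. If $Q(t)=q$, then $t$ is within $O(\frac1{qN_0})$ of a multiple of $2\pi/q$, because $\delta\les\frac1{qN_0}$. So the set of $t\in J$ with $Q(t)\leq Q$ has measure $O(Q/N_0)$. By Lemma \ref{lem:gauss} ii), the contribution of \eqref{tail} to $V_\delta$ is
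$$
\les\int_JQ(t)^{-\frac12+}dt\les\sum_{Q\leq2N_0\text{ dyadic}}Q^{-\frac12+}\frac Q{N_0}\les\delta^{\frac14-}.
$$

\emph{Lower bound.} Let $J'\Subset J$, $N=\delta^{-1/2}$ and $G=F*\psi_\delta$. By \eqref{L4}, $\|G\|_{L^4(J')}\les\delta^{\gamma-}$. If $v\notin\Z$, then distinct $n,m$ with $|n|,|m|\sim N$ satisfy
$$
|h(n)-h(m)|=|n-m||n+m-v|\ges N.
$$
If $v\in\Z$, then $G$ is twice the sum of its terms with $n>0$, and for those the same separation holds. In both cases the off--diagonal terms in \eqref{L2} are negligible. So \eqref{wiener} gives $\|G\|_{L^2(J')}^2\ges N^{1-2k}=\delta^{2\gamma}$, and by Lemma \ref{lem:lower}
\be\label{GL1}
\|G\|_{L^1(J')}\ges\delta^{\gamma+}.
\ee
As before, $\overline F*\psi_\delta=0$ for small $\delta$. Hence \eqref{L1V} proves \eqref{two} for $\re F$ and $\im F$.

In particular $F$ does not vanish identically on $J$, and we may choose $J'$ so that $|F|\ges1$ on $J'$. Since $\int\psi=0$ and $\overline F*\psi_\delta=0$,
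$$
(|F|^2*\psi_\delta)(t)=\overline{F(t)}\,G(t)+\int\psi(y)\,|F(t-\delta y)-F(t)|^2dy.
$$
Each unit interval contains $h(n)$ for only $O(1)$ integers $n$. Almost orthogonality therefore gives
$$
\|F(\cdot-\tau)-F\|_{L^2(J')}^2\les\sum_n|\widehat g(n)|^2\min\{1,\tau^2h(n)^2\}\les|\tau|^{2\gamma}.
$$
So the last integral has $L^1(J')$ norm $O(\delta^{2\gamma})$. Together with \eqref{GL1} and \eqref{L1V}, this proves \eqref{two} for $|F|^2$.
\end{proof}

\subsection{Nonlinear equations}
\begin{proof}[Proof of Theorem \ref{thm:nonlin}]
We use two facts that Erdo\u{g}an and Shakan \cite[Section 3.1]{ES} derived from the smoothing estimates of \cite{EGT} and \cite{ET}. Let $g\in BV(\T)$, and let $w$ be the nonlinear solution minus the linear solution with the same data. For the Wick ordered cubic NLS equation, $w$ is locally $C^\alpha$ in $(t,x)$ for all $\alpha<\frac12$. For the KdV equation with real data of mean zero, the same holds for all $\alpha<\frac13$. We take $u$ to be the sum of \eqref{sol} and this continuous function.

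The trace of $w$ on any line thus has $V_\delta\les\delta^{\frac12-}$ in the first case, and $V_\delta\les\delta^{\frac13-}$ in the second. For the linear part, $V_\delta$ lies between $\delta^{\gamma+}$ and $\delta^{\gamma-}$. Here $\gamma=\frac14$ in the first case, by \eqref{two}, and $\gamma=\frac16$ in the second, by the proof of Theorem \ref{thm:main}. By subadditivity the nonlinear solution obeys the same bounds, and Lemma \ref{lem:box} applies.

Finally, if $g$ has mean $m$ in part ii), then $u(t,x)=m+u_1(t,x-mt)$, where $u_1$ solves the KdV equation with data $g-m$. This only replaces $v$ by $v-m$.
\end{proof}

\end{document}
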